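\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

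\title[Collapsing orbits and arithmeticity]{Collapsing orbits of maximal tori and arithmeticity of discrete subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split real or a complex semisimple group, let $A$ be a
maximal connected $\R$-diagonalizable subgroup, and let $\Gamma$ be an
arbitrary discrete subgroup of $G$. We prove that the injectivity radius
of $G/\Gamma$ tends to zero along an $A$-orbit only if finitely many
unipotent elements of $\Gamma$ are responsible for it. For lattices this
follows from the description of divergent orbits by Margulis and by
Tomanov and Weiss. We also prove a Kazhdan--Margulis theorem in which the
conjugating element lies in $A$. As an application, we show that a
complete manifold locally isometric to $\SL_n(\R)/\mathrm{SO}(n)$,
$n\geq 3$, whose injectivity radius tends to zero along a single maximal
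flat has finite volume, and is commensurable with the quotient by
$\SL_n(\Z)$. Neither finite generation nor Zariski density is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $k=\R$ or $\C$, let $\G$ be a simply connected semisimple algebraic
group which is split over $k$, and put $G=\G(k)$. Fix a maximal $k$-split
torus $\T$ of $\G$. Let $\fa$ be the set of elements of the Lie algebra of
$\T$ on which all roots are real, and let $A=\exp\fa$. Every non-zero
$Y\in\fa$ defines a horospherical subgroup
$$
N(Y)=\{u\in G : \exp(-tY)\,u\exp(tY)\to e \text{ as } t\to+\infty\}.
$$
Let $\Gamma$ be any discrete subgroup of $G$. The stabilizer of a point
$x=g\Gamma$ of $G/\Gamma$ is $\Gamma_x=g\Gamma g^{-1}$. We measure the
injectivity radius at $x$ by the size $r(x)$ of the smallest non-trivial
element of $\Gamma_x$ (see 2.2). We say that the orbit $Ax$ is
{\it collapsing} if $r(ax)\to 0$ as $a\to\infty$ in $A$.

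When $\Gamma$ is a lattice, an orbit is collapsing exactly when it is
divergent, that is, when the map $a\mapsto ax$ is proper
\cite[Theorem 1.12]{Rag}. In infinite volume properness says little, since
it already holds for $\Gamma=\{e\}$. The problem of describing divergent
orbits then becomes the problem of describing collapsing ones. Our first
result solves it for all discrete subgroups.

\begin{thm}\label{main}
Let $\Gamma$ be a discrete subgroup of $G$ and let $x\in G/\Gamma$. The
following conditions are equivalent:
\begin{enumerate}
\item[(i)] the orbit $Ax$ is collapsing;
\item[(ii)] $\Gamma_x\cap N(Y)\neq\{e\}$ for every non-zero $Y\in\fa$;
\item[(iii)] there are $C,\delta>0$ such that
$r(\exp(Y)x)\leq Ce^{-\delta\|Y\|}$ for all $Y\in\fa$.
\end{enumerate}
If they hold, then the Zariski closure in $\G$ of the group generated by
the intersections in {\rm (ii)} is semisimple and contains $\T$.
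\end{thm}

Only finitely many distinct groups $N(Y)$ occur, so (ii) is a condition on
finitely many unipotent elements. The model for Theorem \ref{main} is the
following result of G.~Margulis.

\begin{thm}[{\cite[Appendix]{TW}}]\label{margulis}
An orbit $Ag\,\SL_n(\Z)$ in $\SL_n(\R)/\SL_n(\Z)$ is divergent if and only
if $g$ is the product of a diagonal matrix and a rational matrix.
\end{thm}

G.~Tomanov and B.~Weiss \cite{TW} extended this to all arithmetic groups,
and Tomanov \cite{To} to $S$-arithmetic groups. Smaller tori were studied
by Weiss \cite{We} and by O.~Solan and N.~Tamam \cite{ST}. In all these
works the rational structure is given in advance, and the elements of
$\Gamma_x$ close to the identity are unipotent. A general discrete group
has no rational structure, and it may have arbitrarily short
non-unipotent elements.

The tool which handles such elements also sharpens the theorem of
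D.~Kazhdan and Margulis \cite{KM}. They proved that every discrete subgroup
has a conjugate which meets a fixed neighborhood of $e$ trivially. If we
conjugate only by $A$, then the elements of $\T(k)$ cannot be moved. This
is the only obstruction.

\begin{thm}\label{KMtorus}
There is a neighborhood $\Omega$ of $e$ in $G$ with the following property.
For every discrete subgroup $\Gamma$ of $G$ there is $a\in A$ such that
$$
a\Gamma a^{-1}\cap\Omega\subset\T(k).
$$
\end{thm}

For an arithmetic lattice, this gives back the compact set meeting all
$A$-orbits which was found in \cite{TW}. Here, however, $\Omega$ depends
only on $G$.

Our main application is that in $\SL_n(\R)$ one collapsing orbit determines
the discrete group up to commensurability.

\begin{thm}\label{SLn}
Let $n\geq 3$, let $\Gamma$ be a discrete subgroup of $G=\SL_n(k)$, let $A$
be the group of positive diagonal matrices in $G$, and let $x\in G/\Gamma$.
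\begin{enumerate}
\item[(a)] The orbit $Ax$ is collapsing if and only if there is a diagonal
matrix $d\in\mathrm{GL}_n(k)$ such that $d^{-1}\Gamma_xd$ contains a
subgroup of finite index in $\SL_n(\Z)$.
\item[(b)] If $k=\R$ and $G/\Gamma$ has a collapsing orbit, then $\Gamma$
is a lattice, commensurable with a conjugate of $\SL_n(\Z)$.
\end{enumerate}
\end{thm}

In Riemannian terms this reads as follows. By a maximal flat of a locally
symmetric manifold we mean a maximal flat $F$ of its universal cover, and
we regard the injectivity radius as a function on $F$.

\begin{cor}\label{flats}
Let $M$ be a complete connected Riemannian manifold locally isometric to
$\SL_n(\R)/\mathrm{SO}(n)$, $n\geq3$. The injectivity radius of $M$ tends to
zero at infinity along some maximal flat if and only if $M$ is
commensurable with $\SL_n(\Z)\backslash\SL_n(\R)/\mathrm{SO}(n)$. In
particular, no such flat exists when $M$ has infinite volume.
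\end{cor}

We can also say exactly which split simple groups behave in this way.

\begin{cor}\label{types}
Let $k=\R$ and let $\G$ be almost simple. Then $\G$ is isomorphic to
$\SL_n$ with $n\geq 3$ if and only if every discrete subgroup of $G$
admitting a collapsing orbit is a lattice.
\end{cor}

Two kinds of earlier criteria for a discrete subgroup of a higher rank
simple group to be a lattice should be compared with Theorem \ref{SLn}.
M.~Fr\c{a}czyk and T.~Gelander \cite{FG} require the injectivity radius to
be bounded on the whole space. I.~Gekhtman, S.~Machado, Solan and
Y.~Yifrach \cite{GMSY} allow its maximum over large balls to grow very
slowly. Our hypothesis concerns one flat only. H.~Oh \cite{Oh}, and
Y.~Benoist and S.~Miquel \cite{BM}, assume that the group is Zariski dense
and contains a lattice of a horospherical subgroup. In Theorem
\ref{SLn}(b) both properties are conclusions. We do not treat the other
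real forms, and we do not decide whether a collapsing orbit forces a
{\it Zariski dense} subgroup to be a lattice outside type $A$.

We fix notation in \S2. The main new ingredient is in \S3, where we show
that a finite subset of $A$ suffices to expand the off-diagonal parts of all
elements of any nilpotent subalgebra. In \S4 we feed this into the
iteration devised by Margulis for Theorem \ref{margulis}, in the form used
in \cite{TW} and \cite[\S6]{To}. We then eliminate the non-unipotent
elements and obtain Theorems \ref{main} and \ref{KMtorus}. Theorem
\ref{SLn} and its corollaries are proved in \S5.

\section{Preliminaries: notation and small elements}

A discrete subgroup of $\G(\R)$ is discrete in $\G(\C)$, and the group $A$
is the same for both. It is therefore enough to prove Theorems \ref{main}
and \ref{KMtorus} for $k=\C$. We assume $k=\C$ until the end of \S4.

\subsection{Roots and norms}
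We regard $G$ as a group of matrices. Let
$$
\fg=\ft\oplus\bigoplus_{\alpha\in\Phi}\fg_\alpha
$$
be the root decomposition of its Lie algebra, so that $\ft=\fa\oplus i\fa$.
Accordingly we write $X=X_0+\sum_\alpha X_\alpha$ for $X\in\fg$. We
abbreviate $\Ad(a)X$ to $aX$. Note that $(aX)_0=X_0$ for $a\in A$.

Choose norms on $\ft$ and on the lines $\fg_\alpha$. For a system of
positive roots $P\subset\Phi$ put
$$
\nu_P(X)=\max_{\alpha\in P}\|X_\alpha\|,\qquad
\nu(X)=\max_{\alpha\in\Phi}\|X_\alpha\|,\qquad
\|X\|=\max(\|X_0\|,\nu(X)).
$$
The Lie algebra of $N(Y)$ is $\fn(Y)=\bigoplus_{\alpha(Y)>0}\fg_\alpha$. To
$X\in\fg$ we attach the open convex cone
$$
K(X)=\{Y\in\fa : \alpha(Y)>0\text{ whenever }X_\alpha\neq0\}.
$$
Thus $Y\in K(X)$ if and only if $X\in\ft+\fn(Y)$.

A {\it nilpotent subalgebra} is a complex subalgebra of $\fg$ which is
nilpotent as an abstract Lie algebra. It may contain semisimple elements.
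If $X=X_s+X_n$ is the Jordan decomposition of an element of a nilpotent
subalgebra $\fm$, then $\ad X$ is nilpotent on $\fm$. Hence
\begin{equation}\label{central}
[X_s,\fm]=0.
\end{equation}

\subsection{Zassenhaus neighborhoods}
By the theorem of Zassenhaus and Kazhdan--Margulis
\cite[Theorem 8.16]{Rag}, there is a neighborhood of $e$ whose intersection
with any discrete subgroup lies in a connected nilpotent Lie subgroup. We
scale the norms so that $\exp$ maps the ball $\|X\|\leq1$ into this
neighborhood, and so that all eigenvalues of the matrices in this ball have
modulus at most $1$. Then:

\medskip
\noindent{\bf (Z)} {\it For every discrete subgroup $\Delta$ of $G$, the set
of $X$ with $\|X\|\leq1$ and $\exp X\in\Delta$ lies in a nilpotent
subalgebra.}
\medskip

Indeed, the elements $\exp X$ lie in a connected nilpotent algebraic group,
which is the direct product of a torus and a unipotent group $U$. Each $X_n$
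lies in the Lie algebra of $U$, and each $X_s$ is a polynomial in
$\exp X_s$. So the $X_s$ commute with one another and with $U$.

For $x\in G/\Gamma$ we define
$$
r(x)=\inf\big(\{1\}\cup\{\|X\| : X\neq0,\ \exp X\in\Gamma_x\}\big).
$$

\section{Expansion of nilpotent subalgebras}

\subsection{Main proposition}
The following estimate is uniform even for subalgebras which are arbitrarily
close to $\ft$.

\begin{prop}\label{key}
There is $c>0$ such that for every nilpotent subalgebra $\fm$ there is a
system of positive roots $P$ with
$$
\nu_P(X)\geq c\,\nu(X)\quad\text{for all }X\in\fm.
$$
\end{prop}

For each $P$ choose $t_P\in A$ which multiplies every $\fg_\alpha$,
$\alpha\in P$, by at least $2/c$. Let $\FF$ be the finite set of these
elements. The proposition immediately gives:

\begin{cor}\label{expand}
For every nilpotent subalgebra $\fm$ there is $t\in\FF$ such that
$\nu(tX)\geq2\nu(X)$ for all $X\in\fm$.
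\end{cor}

For Lie algebras of unipotent groups the corresponding statement is
\cite[Proposition 4.1]{TW}; see also \cite[\S3.4]{To}. In that case
uniformity is a matter of compactness. In ours, $\nu$ may vanish on part of
a limit of subalgebras, and we need the next lemma.

\subsection{Limits of nilpotent subalgebras}
A limit of nilpotent subalgebras in a Grassmannian of $\fg$ is again a
nilpotent subalgebra. We call a nilpotent subalgebra $\fm$ {\it separated}
if there is a system of positive roots $P$ such that every $X\in\fm$ with
$\nu_P(X)=0$ lies in $\ft$. This property passes to subalgebras and is
invariant under $A$.

\begin{lem}\label{limit}
Let $\fm_j$ be maximal nilpotent subalgebras converging to a separated
subalgebra $\fm$. Then there are $c>0$ and a system of positive roots $P$
such that, for infinitely many $j$, we have $\nu_P\geq c\,\nu$ on $\fm_j$.
\end{lem}

{\bf Proof.} We pass to subsequences freely. Let $\fs=\fm\cap\ft$, and let
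$\Phi_0$ be the set of roots vanishing on $\fs$. Put
$$
\fl=\ft\oplus\bigoplus_{\alpha\in\Phi_0}\fg_\alpha,\qquad
\fq=\bigoplus_{\alpha\notin\Phi_0}\fg_\alpha .
$$
Then $\fl=\fz\oplus[\fl,\fl]$, where the center $\fz$ contains $\fs$ and is
spanned by $\fz\cap\fa$. Choose $H\in\fs$ with $\alpha(H)\neq0$ for all
$\alpha\notin\Phi_0$, and choose $H_j\in\fm_j$ tending to $H$. (The case
$\fs=0$, in which $\fz=\fq=0$, is allowed.)

We first move $\fm_j$ into $\fl$. The map $\fq\times\fl\to\fg$,
$(B,L)\mapsto e^{\ad B}L$, has invertible differential at $(0,H)$. Hence
$H_j=e^{\ad B_j}L_j$ with $B_j\in\fq$, $B_j\to0$ and $L_j\in\fl$,
$L_j\to H$. The subalgebra $\fm_j'=e^{-\ad B_j}\fm_j$ is maximal nilpotent
and contains $L_j$. The operator $\ad L_j$ is nilpotent on $\fm'_j$. It
preserves $\fl$ and $\fq$, and for large $j$ it is invertible on $\fq$.
Therefore $\fm_j'\subset\fl$. By maximality $\fz\subset\fm'_j$, so that
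$$
\fm_j'=\fz\oplus\fv_j,\qquad \fv_j\subset[\fl,\fl].
$$
We may assume that $\fv_j\to\fv$. Then $\fm=\fz\oplus\fv$ and
$\fv\cap\ft\subset\fz\cap[\fl,\fl]=0$. Let $P_0$ be a system of positive
roots which shows that $\fm$ is separated. Then $\nu_{P_0}$ is a norm on
$\fv$. So there is $c_1>0$ such that, for large $j$,
\begin{equation}\label{est1}
\nu_{P_0}(V)\geq c_1\|V\|\quad\text{for all }V\in\fv_j.
\end{equation}

Next we choose the signs of the roots outside $\Phi_0$. We may enumerate
these roots as $\beta_1,\dots,\beta_N$ in such a way that
$\|(B_j)_{\beta_1}\|\geq\dots\geq\|(B_j)_{\beta_N}\|$ for all $j$. Let $I$ be
the set of indices $i$ for which $\beta_i|_\fz$ is not a linear combination
of the preceding restrictions. The forms $\beta_h|_\fz$, $h\in I$, are
linearly independent. Moreover, each $\beta_i|_\fz$ is a combination of
those with $h\in I$ and $h\leq i$. Since
$[B_j,Z]_\beta=-\beta(Z)(B_j)_\beta$, there is $c_2>0$, independent of $j$,
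such that
\begin{equation}\label{est2}
\max_{h\in I}\|[B_j,Z]_{\beta_h}\|\geq c_2\|[B_j,Z]\|
\quad\text{for all }Z\in\fz.
\end{equation}
Choose $Y_1\in\fz\cap\fa$ with $\beta_h(Y_1)>0$ for $h\in I$ and
$\beta_i(Y_1)\neq0$ for all $i$. Let $Y_0$ lie in the Weyl chamber of $P_0$.
Let $P$ consist of the roots which are positive on $Y_1+\tau Y_0$ for small
$\tau>0$. Then $P\cap\Phi_0=P_0\cap\Phi_0$, and $\beta_h\in P$ for $h\in I$.

Now let $X\in\fm_j$. Write $X=e^{\ad B_j}(Z+V)$ with $Z\in\fz$ and
$V\in\fv_j$, and put $W=V+[B_j,Z]$. The two summands of $W$ lie in $\fl$ and
in $\fq$. So $\|W\|$ is the larger of their norms, and (\ref{est1}),
(\ref{est2}) give $\nu_P(W)\geq c_3\|W\|$ with $c_3=\min(c_1,c_2)$. We have
$X=Z+W+R$, where
$$
R=(e^{\ad B_j}-1)V+\sum_{m\geq2}\frac{1}{m!}(\ad B_j)^{m-1}[B_j,Z].
$$
Thus $\|R\|\leq\varepsilon_j\|W\|$, where $\varepsilon_j\to0$ does not
depend on $X$. As $Z\in\ft$, we get
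$$
\nu_P(X)\geq(c_3-\varepsilon_j)\|W\|,\qquad
\nu(X)\leq(1+\varepsilon_j)\|W\|.
$$
The lemma follows with $c=c_3/2$. \qed

\subsection{Proof of Proposition \ref{key}}
We first show that every nilpotent subalgebra $\fm$ is separated.

Suppose that $\ft$ normalizes $\fm$. Then $\ft+\fm$ is solvable, so it lies
in a Borel subalgebra containing $\ft$. For the corresponding $P$ we have
$\nu_P=\nu$ on $\fm$. Hence $\fm$ is separated.

In general we may assume that $\fm$ is maximal. Choose $Y\in\fa$ such that
the numbers $\alpha(Y)$, $\alpha\in\Phi$, are distinct and non-zero. As
$j\to\infty$, the subalgebras $\exp(jY)\fm$ converge to an
$\ad Y$-invariant subalgebra. The eigenspaces of $\ad Y$ are $\ft$ and the
root spaces, so the limit is normalized by $\ft$ and is therefore separated.
By Lemma \ref{limit}, some $\exp(jY)\fm$ is separated. Hence so is $\fm$.

If the proposition were false, there would be maximal nilpotent subalgebras
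$\fm_j$ such that, for every $P$, the inequality $\nu_P\geq\nu/j$ fails on
$\fm_j$. A subsequence converges, and we have just seen that its limit is
separated. This contradicts Lemma \ref{limit}. \qed

\section{Proofs of Theorems \ref{main} and \ref{KMtorus}}

Replacing $\Gamma$ by $\Gamma_x$, we assume that $x=e\Gamma$. Put
$$
\XX=\{X\in\fg : \exp X\in\Gamma\text{ and }\|aX\|\leq1\text{ for some }a\in A\}.
$$
Every $X\in\XX$ satisfies $\|X_0\|\leq1$, and its eigenvalues have modulus
at most $1$. Hence $\exp$ is injective on $\XX$, and {\it bounded subsets of
$\XX$ are finite}.

\subsection{The iteration}
Fix $0<\varepsilon<1$ such that $\nu(tX)\geq\varepsilon\nu(X)$ for all
$t\in\FF$ and $X\in\fg$. This number does not depend on $\Gamma$. For
$0<\eta\leq1$ and $a\in A$ consider the finite set
$$
\XX_\eta(a)=\{X\in\XX : \|X_0\|\leq\eta,\ \ 0<\nu(aX)<\varepsilon\}.
$$

\begin{lem}\label{push}
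For every $a\in A$ there are $m\geq0$ and elements $a_0=a,a_1,\dots,a_m$,
with $a_{i+1}\in\FF a_i$, such that $\XX_\eta(a_m)=\emptyset$ and, if
$m\geq1$, some $X\in\XX_\eta(a_{m-1})$ satisfies $\nu(aX)\leq2^{1-m}$.
\end{lem}

{\bf Proof.} Suppose that $a_i$ has been defined and that
$\XX_\eta(a_i)\neq\emptyset$. Apply (Z) to $a_i\Gamma a_i^{-1}$. By
Corollary \ref{expand} there is $t\in\FF$ such that
$\nu(ta_iX)\geq2\nu(a_iX)$ for all $X\in\XX$ with $\nu(a_iX)\leq1$. Put
$a_{i+1}=ta_i$.

If $X\in\XX_\eta(a_{i+1})$, then $\nu(a_iX)<1$ by the choice of
$\varepsilon$. Therefore
$$
\nu(a_iX)\leq\tfrac12\nu(a_{i+1}X)\quad\text{and}\quad X\in\XX_\eta(a_i).
$$
By induction, every $X\in\XX_\eta(a_i)$ lies in the finite set $\XX_\eta(a)$
and satisfies $0<\nu(aX)\leq2^{-i}$. So $\XX_\eta(a_i)$ is eventually empty,
and we take for $m$ the first index at which this happens. \qed

\medskip

{\bf Proof of Theorem \ref{KMtorus}.} Let
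$\Omega=\{\exp X:\|X\|<\varepsilon\}$. By Lemma \ref{push} there is $a\in A$
with $\XX_1(a)=\emptyset$. Suppose that $\|X\|<\varepsilon$ and
$\exp X\in a\Gamma a^{-1}$. Then $a^{-1}X$ lies in $\XX$ but not in
$\XX_1(a)$. Hence $\nu(X)=0$, that is, $X\in\ft$. \qed

\subsection{A finite covering by cones}
We need two properties of the cones $K(X)$.

\begin{lem}\label{cones}
\begin{enumerate}
\item[(a)] If $X,X'\in\XX$ and $K(X)\cap K(X')\neq\emptyset$, then
$[X_s,X']=0$.
\item[(b)] There is $0<\eta\leq1$ such that $\|X_0\|>\eta$ for every non-zero
semisimple $X\in\XX$ with $K(X)\neq\emptyset$.
\end{enumerate}
\end{lem}

{\bf Proof.} (a) Let $Y$ lie in both cones, and let $a=\exp(-jY)$ with $j$
large. Then $\|aX\|\leq1$ and $\|aX'\|\leq1$. Apply (Z) and (\ref{central}).

(b) A non-empty cone $K(X)$ contains a Weyl chamber, and there are finitely
many chambers. So it is enough to consider the semisimple $X\in\XX$ which
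lie in $\ft+\fn(Y)$ for one fixed regular $Y$. By (a) they commute with one
another. Their linear span therefore consists of semisimple elements and
meets $\fn(Y)$ trivially. Thus $X\mapsto X_0$ is injective on this span.
Since $\|X_0\|\leq1$ on $\XX$, the elements in question form a bounded, hence
finite, set. Its non-zero members have $X_0\neq0$. \qed

\medskip

From now on $\eta$ is as in Lemma \ref{cones}(b).

\begin{prop}\label{cover}
If $Ax$ is collapsing, then there is a finite set $S\subset\XX$ of
non-semisimple elements such that
$\bigcup_{X\in S}K(X)=\fa\setminus\{0\}$.
\end{prop}

{\bf Proof.} Let $\KK=\{a\in A:\XX_\eta(a)=\emptyset\}$. A non-zero
$X\in\XX\cap\ft$ is semisimple and has $K(X)=\fa$, so $\|X\|>\eta$. It
follows that $r(ax)\geq\min(\eta,\varepsilon)$ for $a\in\KK$. As the orbit is
collapsing, $\KK$ is relatively compact. Hence the set
$$
S'=\bigcup_{a\in\FF^{-1}\KK}\XX_\eta(a)
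$$
is bounded, and therefore finite.

Let $Y\neq0$, and apply Lemma \ref{push} to $a=\exp(-jY)$. The last point
$a_m$ belongs to $\KK\cap\FF^ma$, so $m=m(j)\to\infty$. For each large $j$ we
obtain an element $X\in S'$ with $\nu(\exp(-jY)X)\leq2^{1-m(j)}$. The same
$X$ occurs for infinitely many $j$, and for this $X$ we have $Y\in K(X)$.

Let $S$ be the set of $X\in S'$ with $K(X)\neq\emptyset$. By the choice of
$\eta$, no element of $S$ is semisimple. Finally, $0\notin K(X)$ for
$X\in S$, because $X\notin\ft$. \qed

\subsection{Elimination of the semisimple parts}
The elements of $S$ need not be nilpotent a priori, and the behavior of $r$
along a single ray cannot show that they are. For example, in $\SL_3(\R)$ let
$H=\mathrm{diag}(1,1,-2)$, and let $E_{ij}$ denote the matrix units. The
elements
$$
\exp\big((p+q\sqrt2)H+(p-q\sqrt2)E_{12}\big),\qquad p,q\in\Z,
$$
form a discrete group without non-trivial unipotent elements. Yet $r$ tends
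to zero along every ray in $A$ which contracts $E_{12}$. The next proposition
uses the fact that the cones cover {\it all} directions.

\begin{prop}\label{nilp}
Let $S$ be as in Proposition \ref{cover}. Then $S\cap\fn(Y)\neq\emptyset$ for
every non-zero $Y\in\fa$.
\end{prop}

{\bf Proof.} For $Y\neq0$ let $S_Y=\{X\in S:Y\in K(X)\}$. These sets are
non-empty, and we must find in each of them an element with $X_0=0$. It is
enough to do so when $S_Y$ is minimal among them with respect to inclusion.
Let $S_Y$ be minimal, let $X\in S_Y$, and suppose that $X_0\neq0$.

Let $U=\bigcap_{Y'\in K(X)}N(Y')$. The element $X$ belongs to the Lie algebra
of the connected solvable algebraic group $\T U$. By
\cite[10.6 and 11.8]{Bo}, $X_n$ lies in the Lie algebra of $U$, and
$X_s=\Ad(u)X_0$ for some $u\in U$. Let $\fl$ be the centralizer of $X_0$ in
$\fg$. Choose a non-zero $Z\in\fa$ on which all roots of $\fl$ vanish; the
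real or the imaginary part of $X_0$ will do. Put $Y_t=Y+tZ$ for $t\in\R$.
Then
\begin{equation}\label{same}
\fl\cap(\ft+\fn(Y_t))=\fl\cap(\ft+\fn(Y)).
\end{equation}
Since $X$ is not semisimple, $\Ad(u^{-1})X_n$ is a non-zero element of
$\fl\cap\fn(Y)$. So some root of $\fl$ is positive on $Y$, and consequently
$Y_t\neq0$ for every $t$.

The set $J=\{t\in\R:S_Y\subset S_{Y_t}\}$ is an open interval containing $0$.
We claim that
\begin{equation}\label{constant}
S_{Y_t}=S_Y\quad\text{for all }t\in J.
\end{equation}
Indeed, let $t\in J$ and $X'\in S_{Y_t}$. Then $Y_t\in K(X)\cap K(X')$, so
$\Ad(u^{-1})X'\in\fl$ by Lemma \ref{cones}(a). As $u\in N(Y)\cap N(Y_t)$, the
map $\Ad(u)$ preserves both $\ft+\fn(Y)$ and $\ft+\fn(Y_t)$. Now (\ref{same})
gives $X'\in\ft+\fn(Y)$, which proves (\ref{constant}).

Suppose that $J$ has a finite endpoint $t_1$. The cones $K(X')$ are open, so
(\ref{constant}) implies $S_{Y_{t_1}}\subset S_Y$. The inclusion is strict
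because $t_1\notin J$. Since $Y_{t_1}\neq0$, this contradicts the minimality
of $S_Y$.

Therefore $J=\R$, and $S_{Y_t}$ does not depend on $t$. But an element of
$S_Z$ lies in $S_{Y_t}$ for all large positive $t$, and does not lie in it
for large negative $t$. This contradiction shows that $X_0=0$. \qed

\subsection{Proof of Theorem \ref{main}}
Propositions \ref{cover} and \ref{nilp} show that (i) implies (ii). Clearly
(iii) implies (i).

Assume (ii). For each of the finitely many algebras $\fn(Y)$, $Y\neq0$,
choose a non-zero $X\in\fn(Y)$ with $\exp X\in\Gamma$. The function
$$
Y\longmapsto\max_X\ \min\{\alpha(Y):X_\alpha\neq0\},
$$
where the maximum is over the chosen elements, is continuous and positive on
the unit sphere of $\fa$. Let $\delta>0$ be its minimum there. Then
$r(\exp(-Y)x)\leq Ce^{-\delta\|Y\|}$ for all $Y$, which is (iii).

It remains to study the Zariski closure $\HH$ of the group generated by the
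intersections $\Gamma\cap N(Y)$. It is generated by one-parameter unipotent
subgroups, so it is connected and has no non-trivial characters. By
Chevalley's theorem \cite[5.1]{Bo}, $\HH$ is then the stabilizer of a vector
$v$ in a rational representation of $\G$. We identify $\fa$ with its dual by
the Killing form, and write $v=\sum v_\mu$ as a sum of weight vectors.

Let $\lambda$ be a weight of greatest Euclidean length with
$v_\lambda\neq0$, and suppose that $\lambda\neq0$. By (ii) there is a
non-zero $X\in\fn(-\lambda)$ with $Xv=0$. Among the weights occurring in $v$,
the function $\mu\mapsto\langle\mu,\lambda\rangle$ attains its maximum only
at $\lambda$. Choose $Y$ close to $\lambda$ so that the same holds for
$\mu\mapsto\mu(Y)$, and so that the roots take distinct values at $Y$. Let
$\alpha$ maximize $\alpha(Y)$ among the roots with $X_\alpha\neq0$. The
component of $Xv$ of weight $\lambda+\alpha$ is $X_\alpha v_\lambda$. It is
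non-zero by the representation theory of $\mathfrak{sl}_2$, since
$\langle\lambda,\alpha\rangle<0$. This is a contradiction. Hence $v$ has
weight zero, and $\T\subset\HH$.

The roots occurring in the unipotent radical of $\HH$ lie in a system of
positive roots. Their sum is the restriction to $\T$ of a character of $\HH$,
so it is zero. Thus the unipotent radical is trivial. A connected reductive
group without non-trivial characters is semisimple. \qed

\section{Application to arithmeticity}

In this section $k$ is again $\R$ or $\C$.

\subsection{Elementary matrices}
For disjoint non-empty subsets $I,J$ of $\{1,\dots,n\}$, let $M(I,J)$ be the
$k$-span of the matrix units $E_{ij}$ with $i\in I$, $j\in J$. Given a
subgroup $\Delta$ of $\SL_n(k)$, we call the pair $(I,J)$ {\it occupied} if
$1+X\in\Delta$ for some non-zero $X\in M(I,J)$.

\begin{lem}\label{occupied}
If all pairs with $I\cup J=\{1,\dots,n\}$ are occupied, then all pairs are
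occupied.
\end{lem}

{\bf Proof.} We use descending induction on $\#(I\cup J)$. Let
$l\notin I\cup J$. By induction there are non-zero
$X\in M(I,J\cup\{l\})$ and $X'\in M(I\cup\{l\},J)$ with
$1+X,\,1+X'\in\Delta$. If the $l$-th column of $X$ or the $l$-th row of $X'$
is zero, we are done. Otherwise $XX'$, which is the product of this column
and this row, is a non-zero element of $M(I,J)$. Since $X^2=X'^2=X'X=0$, we
have
$$
(1+X)(1+X')(1+X)^{-1}(1+X')^{-1}=1+XX'.
$$
So $(I,J)$ is occupied. \qed

\medskip

We shall also use the following theorem of J.~Tits.

\begin{thm}[\cite{Ti}]\label{tits}
Let $n\geq3$ and $m\geq1$. The matrices $1+mE_{ij}$, $i\neq j$, generate a
subgroup of finite index in $\SL_n(\Z)$.
\end{thm}

\subsection{Proof of Theorem \ref{SLn}}
(a) A subgroup of finite index in $\SL_n(\Z)$ meets every root subgroup
non-trivially, and so do its conjugates by diagonal matrices. By Theorem
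\ref{main}, the condition is therefore sufficient.

Conversely, let $Ax$ be collapsing. If $I\cup J=\{1,\dots,n\}$, then
$1+M(I,J)$ is one of the groups $N(Y)$. By Theorem \ref{main} and Lemma
\ref{occupied}, each of the discrete groups
$$
\Lambda_{ij}=\{t\in k:1+tE_{ij}\in\Gamma_x\},\qquad i\neq j,
$$
is non-zero. After conjugating $\Gamma_x$ by a diagonal matrix
$d\in\mathrm{GL}_n(k)$, we may assume that $1\in\Lambda_{1j}$ for all
$j\geq2$.

Let $V_{ij}$ be the $\Q$-span of $\Lambda_{ij}$. By discreteness it has
dimension $1$ or $2$. Taking commutators gives
$$
V_{ij}V_{jl}\subset V_{il}\quad\text{for distinct }i,j,l.
$$
Hence $\dim V_{ij}\leq\dim V_{il}$ and $\dim V_{jl}\leq\dim V_{il}$ for all
such triples. As $n\geq3$, all the $V_{ij}$ have the same dimension. For
distinct $i,j\geq2$, our normalization gives
$V_{i1}\subset V_{ij}\subset V_{1j}$, so these three spaces coincide. It
follows that every $V_{ij}$ contains $1$. Thus some integer $m\geq1$ lies in
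all the groups $\Lambda_{ij}$, and Theorem \ref{tits} applies.

(b) By (a), $\Gamma$ contains a lattice of $\SL_n(\R)$ which is conjugate to
a subgroup of finite index in $\SL_n(\Z)$. A lattice has finite index in
every discrete subgroup containing it. \qed

\subsection{Proof of Corollary \ref{flats}}
The diagonal flat shows that the condition is sufficient. For the converse,
let $o$ be the base point of $\SL_n(\R)/\mathrm{SO}(n)$, and let $\Lambda$ be
the group of deck transformations of $M$. It is a torsion-free discrete group
of isometries. The group $\mathrm{PSL}_n(\R)$ is open and of finite index in
the full isometry group. Let $\Gamma$ be the preimage in $\SL_n(\R)$ of
$\Lambda\cap\mathrm{PSL}_n(\R)$.

Suppose that the injectivity radius tends to zero along the flat $gAo$, and
let $a_j\to\infty$ in $A$. There are non-trivial elements
$h_j\in(ga_j)^{-1}\Lambda(ga_j)$ with $h_jo\to o$. Along a subsequence they
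converge to an element $h$ of the compact stabilizer of $o$. Any given open
neighborhood of the identity in $\mathrm{PSL}_n(\R)$ contains some power
$h^m$ with $m\geq1$. It then contains $h_j^m$ for infinitely many $j$, and
$h_j^m\neq e$ because $\Lambda$ is torsion-free. Thus
$\liminf r(a_j^{-1}g^{-1}\Gamma)=0$ for every sequence $a_j\to\infty$. So the
orbit $Ag^{-1}\Gamma$ is collapsing, and Theorem \ref{SLn}(b) applies. \qed

\subsection{Proof of Corollary \ref{types}}
One implication is Theorem \ref{SLn}(b). In each remaining case we exhibit a
discrete group which satisfies condition (ii) of Theorem \ref{main} and is
not a lattice.

For $\G=\SL_2$ take the group generated by $1+3E_{12}$ and $1+3E_{21}$. It is
well known to have infinite index in $\SL_2(\Z)$.

Suppose that $\G$ is not of type $A$, and give $\G$ and $\T$ their split
$\Q$-structure. Some simple root $\alpha_0$ has coefficient $m\geq2$ in the
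highest root. Following Borel and de Siebenthal, consider the roots whose
$\alpha_0$-coefficient is divisible by $m$. They form a proper closed
symmetric subsystem $\Psi$. It has full rank, since it contains the highest
root and all simple roots other than $\alpha_0$. Let $\HH$ be the
corresponding proper semisimple $\Q$-subgroup of $\G$. Every non-zero
$Y\in\fa$ makes some root of $\Psi$ positive, so $\HH(\Z)$ satisfies (ii).
This group is not Zariski dense in $\G$, so by the Borel density theorem it
is not a lattice in $G$. \qed

\end{document}
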